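\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\def\RR{{\mathbb{R}}}
\def\CC{{\mathbb{C}}}
\def\cO{{\mathcal{O}}}
\def\scrK{{\mathscr{K}}}
\def\scrH{{\mathscr{H}}}
\def\cell{\mathbf{c}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\col}{\operatorname{col}}

\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{dfn}[subsubsection]{Definition}

\title[Polyhedral approximation of isotropic submanifolds]
{Polyhedral approximation of isotropic submanifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

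\begin{document}
\begin{abstract}
We show that a smooth isotropic immersion (resp.\ embedding) of an arbitrary
manifold in $\RR^{2n}$ is a $C^1$-limit of piecewise linear isotropic
immersions (resp.\ embeddings). This was known for the $2$-torus. For a closed
$k$-manifold, a $C^1$-error $\cO(N^{-1})$ is reached with $\cO(N^k)$
simplices, and this rate is optimal. It follows that symplectic
diffeomorphisms are $C^1$-limits of piecewise linear ones. The method also
shows that every symplectic manifold has a bi-Lipschitz Darboux atlas with
piecewise linear transition maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Rollin proved in~\cite{Rol} that smooth isotropic immersions of the $2$-torus
in $\RR^{2n}$ can be $C^1$-approximated by piecewise linear isotropic
immersions. Our main theorem removes the restrictions on the dimension, the
topology and the compactness of the source. Manifolds have positive dimension
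and no boundary.

\begin{theointro}\label{theo:main}
Let $\ell:\Sigma\to\RR^{2n}$ be a smooth isotropic immersion (resp.\ embedding)
of any smooth manifold, and let $\epsilon:\Sigma\to(0,\infty)$ be continuous.
There is a piecewise linear isotropic topological immersion (resp.\ embedding)
$f:\Sigma\to\RR^{2n}$ such that
$$
|f-\ell|+|df-d\ell|<\epsilon
$$
on every facet, and such that the Liouville form has the same periods along
$f$ and along $\ell$.
\end{theointro}

The theorem is proved together with three complements.
\begin{enumerate}
\item[(i)] Leaving aside the periods, $\RR^{2n}$ may be replaced by its
quotient $\RR^{2n}/\Gamma$ by a discrete group of translations.
\item[(ii)] If $\ell$ is totally geodesic near a closed set $Z$, we may require
that $f=\ell$ on~$Z$.
\item[(iii)] Instead of (ii), we may require that $f$ be piecewise linear with
respect to a prescribed smooth triangulation of $\Sigma$.
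\end{enumerate}
For closed manifolds we also find the sharp order of approximation.

\begin{theointro}\label{theo:rate}
In Theorem~\ref{theo:main}, assume that $\Sigma$ is closed, of dimension $k$.
There are constants $C,c>0$, depending on $\ell$, with the following
properties.
\begin{enumerate}
\item For every large integer $N$, there are a smooth triangulation of $\Sigma$
with at most $CN^k$ simplices and an isotropic topological immersion (resp.\
embedding) $f_N$, affine on each simplex, such that
$$
\|f_N-\ell\|_{C^0}\leq CN^{-2},\qquad \|f_N-\ell\|_{C^1}\leq CN^{-1}.
$$
\item Any map $f$, isotropic or not, which is affine on the simplices of a
smooth triangulation with $\Lambda$ facets satisfies
$\|f-\ell\|_{C^1}\geq c\Lambda^{-1/k}$.
\end{enumerate}
\end{theointro}

Since Theorem~\ref{theo:main} holds in every dimension, it applies to graphs of
symplectic maps.

\begin{corintro}\label{cor:symp}
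Let $\Psi:O\to O'$ be a symplectic diffeomorphism between open subsets of
$\RR^{2n}/\Gamma$, and let $\epsilon:O\to(0,\infty)$ be continuous. There is a
piecewise linear symplectic homeomorphism $\Psi':O\to O'$ with
$\operatorname{dist}(\Psi',\Psi)+|d\Psi'-d\Psi|<\epsilon$. If $\Psi$ is the
identity near a closed subset of $O$, then $\Psi'$ can be chosen equal to the
identity on that subset.
\end{corintro}

The Gromov--Lees theorem gives a second consequence.

\begin{corintro}\label{cor:hprin}
Let $\Sigma$ be a closed $k$-manifold such that $T\Sigma\otimes\CC$ is
isomorphic to a complex subbundle of $\Sigma\times\CC^n$. Every continuous map
$\Sigma\to\RR^{2n}$ is a uniform limit of piecewise linear isotropic
topological immersions, which can be chosen to be embeddings if $k<n$.
\end{corintro}

For instance, all closed orientable surfaces have polyhedral Lagrangian
immersions in $\RR^4$, and all closed orientable $3$-manifolds have polyhedral
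Lagrangian immersions in $\RR^6$. Our last result concerns abstract symplectic
manifolds.

\begin{theointro}\label{theo:atlas}
Every smooth symplectic manifold $(X,\omega_X)$ has an atlas of bi-Lipschitz
charts, symplectic almost everywhere, whose transition maps are piecewise
linear. In particular, there are a locally finite simplicial complex $\scrK$
and a locally bi-Lipschitz homeomorphism $\phi:|\scrK|\to X$ such that
$\phi^*\omega_X$ agrees almost everywhere on each facet with a constant
symplectic form, and the star of each vertex embeds in $\RR^{2n}$ by a map
which is affine and symplectic on each facet.
\end{theointro}

\subsection{Some context on piecewise linear symplectic geometry}
Moser's method is not readily available for polyhedra, and few of the basic
facts of symplectic geometry have a known piecewise linear version. The
closest earlier results that we know of are the following.
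\begin{enumerate}
\item Jauberteau, Rollin and Tapie~\cite{JRT} obtained $C^0$-approximations of
isotropic $2$-tori by means of a discrete moment map equation.
Rollin~\cite{Rol} improved this to $C^1$-approximations, with the estimates of
Theorem~\ref{theo:rate}(1). Both papers rely on the conformal flatness of the
torus. As reported in~\cite{JR}, Etourneau~\cite{Et} later gave a softer proof
of Rollin's theorem.
\item A piecewise linear Lagrangian graph is locally the gradient of a $C^1$
piecewise quadratic function. Approximation by such splines is classical, see
Powell--Sabin~\cite{PS} and Sorokina--Worsey~\cite{SW}. Our problem is to
assemble graphs over different planes, including non-Lagrangian ones.
\item Gratza~\cite{Gra} approximated compactly supported Hamiltonian
diffeomorphisms of $\RR^{2n}$ by piecewise linear symplectic maps in the
$C^0$-sense (see the account in~\cite{BD}). The lack of a general construction
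of such maps on the $4$-torus is pointed out in~\cite{Rol2}.
Corollary~\ref{cor:symp} gives $C^1$-density in both settings.
\item Following Eliashberg, Bertelson and Distexhe~\cite{BD} ask whether a
symplectic form can be made constant on the simplices of a smooth
triangulation. They prove this for volume forms. They also approximate
symplectic forms by piecewise constant ones, but leave open whether these have
Darboux charts or are equivalent to the given form. Theorem~\ref{theo:atlas}
answers the bi-Lipschitz version of their question. We do not prove that
$\phi$ can be chosen smooth on each simplex, so the original question is not
settled here.
\end{enumerate}

All the constructions rest on Proposition~\ref{prop:ext}, which extends an
exact piecewise linear isotropic graph with control on its slope and on the
number of its pieces. The graph is sheared and then truncated. Truncation
tears it along some walls. We make all the tears open in the positive
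direction, fill them with conormal pieces, and undo the shear. The estimates
do not involve the shapes of the pieces, so the construction can be repeated
chart after chart, as in Whitehead's triangulation of smooth
manifolds~\cite{Whi}.

The filling is Minty's resolvent of a monotone operator~\cite{Min}. In the
Lagrangian case it amounts to taking the Moreau envelope of a piecewise
quadratic function (see~\cite{RW}). The use of two opposite shears is
reminiscent of the Lasry--Lions regularization~\cite{LL}.

\section{Background material}
This section fixes the vocabulary and prepares the tools needed for the proofs.

\subsection{Basic definitions of symplectic geometry}
On $\RR^{2n}=\CC^n$ we use $\omega=\sum dx_j\wedge dy_j$ and the \emph{Liouville
form} $\lambda=\sum(x_jdy_j-y_jdx_j)$. Thus $d\lambda=2\omega$ and
$f^*\lambda=\omega(f,df)$, and $\lambda$ is invariant under linear symplectic
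maps. Identities involving differentials of locally Lipschitz maps are
understood almost everywhere. Such a map $f$ is \emph{isotropic} if
$f^*\omega=0$.

For a map $F$ defined on a subset of a Euclidean space, put
$$
\|F\|=\max(\sup|F|,\Lip F).
$$
A map defined on a closed ball extends to the whole space with the same norm,
by composition with the projection onto the ball. If $u:\RR^k\to\RR^k$ has
$\Lip u\leq\frac12$, then $\id+u$ is a homeomorphism with $2$-Lipschitz
inverse. We write $A^\eta$ for the open $\eta$-neighborhood of a set $A$.

For $k\leq n$, we split $\RR^{2n}=\RR^k_x\times\RR^k_y\times\RR^{2n-2k}_z$. A
locally Lipschitz map $F=(y,z)$ from an open set of $\RR^k$ to $\RR^{2n-k}$ has
a \emph{graph map} $\gamma_F(x)=(x,F(x))$. A \emph{primitive} of $F$ is a
locally Lipschitz function $h$ such that
\begin{equation}\label{eq:prim}
dh=\gamma_F^*\lambda=x\cdot dy-y\cdot dx+\omega(z,dz).
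\end{equation}

\subsection{Piecewise linear maps}
\subsubsection{Triangulations}
A \emph{triangulation} of a manifold $\Sigma$ is a homeomorphism
$\phi:|\scrK|\to\Sigma$, where $\scrK$ is a locally finite simplicial complex.
It is \emph{smooth} if $\phi$ is a smooth embedding on each closed simplex.
Simplices of top dimension are \emph{facets}. A map $f$ on a smooth manifold is
\emph{piecewise linear} if $f\circ\phi$ is affine on the simplices of some
smooth triangulation. It is piecewise linear \emph{with respect to} a given
triangulation if a subdivision of the latter can be used. A \emph{topological
immersion} is a map which is locally a topological embedding. As in~\cite{Rol},
$C^1$-norms are computed facet by facet, for the metric induced by $\ell$.

We use two classical facts.
\begin{enumerate}
\item[(T1)] A manifold with a piecewise linear atlas has a compatible
triangulation. Given a locally finite family of compact sets, and a piecewise
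linear map to a Euclidean space defined near each of them, we may require each
map to be defined and affine on every simplex that meets the corresponding
compact set~\cite[Chapter~III]{Hud}.
\item[(T2)] Two smooth triangulations $\phi_1,\phi_2$ of $\Sigma$ can be
approximated in the fine $C^1$-topology, after subdivision, by smooth
triangulations $\phi'_1,\phi'_2$ such that $\phi_1'^{-1}\circ\phi'_2$ is
piecewise linear (\cite{Whi}, \cite[\S10]{Mun}).
\end{enumerate}

\subsubsection{Complexity}
An \emph{arrangement} is a finite set of affine hyperplanes of $\RR^k$. It
partitions $\RR^k$ into relatively open convex \emph{faces}. Those of dimension
$k$ are \emph{chambers} and those of dimension $k-1$ are \emph{walls}. A
function on $\RR^k$ is \emph{piecewise affine} (resp.\ \emph{piecewise
quadratic}) if it is continuous and is a polynomial of degree at most $1$
(resp.\ $2$) on each chamber of some arrangement.

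\begin{dfn}
A continuous map $F$ from an open set $\Omega\subset\RR^k$ to a Euclidean space
has complexity at most $M$ if its graph is contained in a union of $M$ affine
$k$-planes.
\end{dfn}

\begin{lemma}\label{lemma:cx}
If $F$ has complexity at most $M$, there are at most $M$ affine maps such that
$F$ agrees with one of them at each point. If $\Omega$ is convex, there is an
arrangement of at most $M^2$ hyperplanes such that $F$ is affine on
$\Omega\cap\sigma$ for each chamber $\sigma$. Any primitive of $F$ is then
affine on $\Omega\cap\sigma$ as well.
\end{lemma}
\begin{proof}
The planes which are not graphs project into hyperplanes of $\RR^k$. By
continuity they can be discarded, which leaves the graphs of distinct affine
maps $F_j$. For each pair, choose a hyperplane containing the set where the two
maps agree. The relatively closed sets $\{F=F_j\}$ then partition the connected
set $\Omega\cap\sigma$, so only one is nonempty. On this set write
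$\gamma_F(x)=p+Ex$ with $E$ linear. If $\gamma_F^*\lambda$ is exact, then
$E^*\omega=0$, so $\gamma_F^*\lambda=\omega(p,E\,dx)$ is constant.
\end{proof}

It follows that complexity is submultiplicative under composition. A
homeomorphism between open sets and its inverse have the same complexity.

\subsection{Immersions and normal fields}
Let $\ell:\Sigma\to\RR^{2n}/\Gamma$ be a smooth isotropic immersion of a
$k$-manifold, endowed with the induced metric. In local statements, $\ell$ is
replaced by a lift to $\RR^{2n}$.

\begin{dfn}\label{dfn:scale}
A scale for $\ell$ consists of a $10^{-3}$-Lipschitz function
$r:\Sigma\to(0,1]$ and a function $\delta\leq10^{-2}$, equal to a positive
constant times $r$ or $\sqrt r$, with the following property. For each
$m\in\Sigma$, after a translation, a unitary map and a dilation by $1/r(m)$,
the map $\ell$ sends $m$ to $0$ and a neighborhood of $m$ diffeomorphically
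onto the graph of a smooth map $L:B(0,100)\subset\RR^k\to\RR^{2n-k}$ with
$$
|L|+|dL|+|d^2L|\leq\delta(m).
$$
These rescaled coordinates are called the chart at $m$.
\end{dfn}

A unitary map takes any isotropic $k$-plane to $\RR^k_x$. By Taylor's formula,
the above bound then holds with $Kr(m)$ on the right, as soon as $r(m)$ is
small, locally uniformly in $m$. If $\Sigma$ is closed, it follows that
\begin{equation}\label{eq:scale}
r=N^{-1},\qquad\delta=KN^{-1}
\end{equation}
is a scale for some $K$ and all large $N$. In general there are scales
$(r,\sqrt r)$ with $r$ below any given positive continuous function. Indeed,
take $r(m)=\inf_{m'}\big(r_0(m')+10^{-3}d(m,m')\big)$, where $r_0>0$ is
continuous and sufficiently small.

\begin{lemma}\label{lemma:cover}
Let $r>0$ be a $10^{-3}$-Lipschitz function on a Riemannian $k$-manifold.
Assume that each point $m$ is the center of a chart onto $B(0,100)$ in which
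lengths, divided by $r(m)$, are Euclidean up to a factor $1.01$. Then there is
a locally finite family of points $m_i$ such that, with $r_i=r(m_i)$ and
$B_i(\rho)=B(m_i,\rho r_i)$:
\begin{enumerate}
\item the balls $B_i(\frac12)$ cover the manifold, and
$d(m_i,m_j)\geq\frac12\min(r_i,r_j)$ for $i\neq j$;
\item call $i\neq j$ neighbors if $B_i(10)$ meets $B_j(10)$; then
$0.95\leq r_j/r_i\leq1.05$ for neighbors, and each index has fewer than $J$
neighbors, where $J$ depends only on $k$.
\end{enumerate}
In particular, there are colors $\col(i)\in\{1,\dots,J\}$ such that neighbors
have different colors.
\end{lemma}
\begin{proof}
Take a maximal family with the separation property. It has the covering
property by maximality. The Lipschitz condition gives the bound on $r_j/r_i$.
In the chart at $m_i$, the neighbors of $i$ give $\frac13$-separated points of
$B(0,25)$, so their number is bounded. Color the indices greedily.
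\end{proof}

A \emph{normal field} is a locally Lipschitz map $\nu:\Sigma\to\RR^{2n}$ with
$\nu(m)$ orthogonal to $d\ell(T_m\Sigma)$. We attach to it the $1$-form
$\theta(\nu)=\omega(\nu,2d\ell+d\nu)$, which does not depend on the choice of
an origin. Expanding $\omega(\ell+\nu,d\ell+d\nu)$ gives
\begin{equation}\label{eq:theta}
(\ell+\nu)^*\lambda=\ell^*\lambda+\theta(\nu)+d\big(\omega(\ell,\nu)\big).
\end{equation}
When we pass to the chart at $m$, the field $\nu$ is divided by $r(m)$, while
$\theta(\nu)$ and its primitives are divided by $r(m)^2$. We identify the
domain of the chart with $B(0,100)$, so that $\ell=\gamma_L$.

\begin{lemma}\label{lemma:normal}
For every $K\geq1$ there are $K',\delta_1>0$, depending only on $n$ and $K$,
such that the following holds on $D=\overline B(0,20)$, in the chart at any
point $m$ with $\delta=\delta(m)\leq\delta_1$.
\begin{enumerate}
\item[(a)] If $\nu$ is a normal field on $D$ with $\|\nu\|\leq K\delta$, then
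$$
\ell+\nu=\gamma_F\circ P_\nu\quad\text{and}\quad
(\ell+\nu)^*\lambda=\theta(\nu)+d\beta_\nu\quad\text{on }D.
$$
Here $F$ is defined on $\RR^k$, the map $P_\nu$ is a homeomorphism of $\RR^k$,
and $\|P_\nu-\id\|\leq10^{-2}$, $\|F\|\leq K'\delta$,
$|\beta_\nu|\leq K'\delta$. The values of $P_\nu$ and $\beta_\nu$ at $x\in D$
depend only on $x$ and $\nu(x)$.
\item[(b)] If $F:\RR^k\to\RR^{2n-k}$ has $\|F\|\leq K\delta$, then for each
$x\in D$ there is a unique normal vector $\nu(x)$ such that $\ell(x)+\nu(x)$
lies on the graph of $F$. Moreover $\|\nu\|\leq K'\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\nu=(\nu_1,\nu_2)\in\RR^k\times\RR^{2n-k}$, and extend $\nu$ and $L$
from $D$ to $\RR^k$. Put $P_\nu=\id+\nu_1$ and $F=(L+\nu_2)\circ P_\nu^{-1}$.
The form $\ell^*\lambda$ is closed, and is $\cO(\delta)$ by the expression
in~\eqref{eq:prim}. Hence $\ell^*\lambda=dh_0$ with $h_0=\cO(\delta)$. By
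\eqref{eq:theta} we may take $\beta_\nu=h_0+\omega(\ell,\nu)$.

(b) The normal vectors at $x$ are the vectors $(-dL_x^Tw,w)$ with
$w\in\RR^{2n-k}$. The condition on $\nu(x)$ reads
\begin{equation}\label{eq:fix}
w=F(x-dL_x^Tw)-L(x).
\end{equation}
For small $\delta$, the right-hand side is a $\frac12$-contraction in $w$ and
is bounded by $(K+1)\delta\leq1$. For $|w|\leq1$ it is
$(2K+1)\delta$-Lipschitz in $x$. Hence there is a unique solution $w(x)$, and
$\|w\|\leq2(2K+1)\delta$.
\end{proof}

\subsection{Tools from convex analysis}
A \emph{Whitney field} $a$ on $\RR^k$ is given by an affine vector field
$a_\sigma$ on the closure of each chamber $\sigma$ of an arrangement, subject
to the following condition. On a wall between $\sigma$ and $\sigma'$, with unit
normal $e$ pointing into $\sigma'$, we have
$$
a_{\sigma'}-a_\sigma=j\,e
$$
for a function $j$, called the \emph{jump}. The jump does not depend on the
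order of the two chambers. Jumps add up when fields are added, on a common
refinement of the arrangements.

If $u:\RR^k\to\RR$ is piecewise quadratic and $\zeta:\RR^k\to\RR^{2n-2k}$ is
piecewise affine, then
\begin{equation}\label{eq:whit}
a\cdot d\xi=du+\tfrac12\omega(\zeta,d\zeta)
\end{equation}
defines a Whitney field on any arrangement adapted to $u$ and $\zeta$. Indeed,
the restriction of the right-hand side to a wall depends only on the
restrictions of $u$ and $\zeta$.

The next lemma is a polyhedral case of Minty's theorem~\cite{Min}.

\begin{lemma}\label{lemma:res}
Let $a$ be a bounded Whitney field with nonnegative jumps, and let $t>0$ satisfy
$t|da_\sigma|\leq\frac12$ for all $\sigma$. Put
$\bar a(\xi)=\conv\{a_\sigma(\xi):\xi\in\overline\sigma\}$. For every
$x\in\RR^k$ there is a unique point $R(x)$ such that
$$
Y(x):=t^{-1}\big(x-R(x)\big)\in\bar a(R(x)).
$$
The map $R$ is $2$-Lipschitz, and its complexity is at most the number of faces
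of the arrangement. If $a$ is given by~\eqref{eq:whit}, then
\begin{equation}\label{eq:res}
Y\cdot dR=d(u\circ R)+\tfrac12\omega\big(\zeta\circ R,d(\zeta\circ R)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi\in\sigma$ and $\xi'\in\sigma'$ be joined by a segment which avoids the
faces of codimension at least $2$. The function
$s\mapsto a(\xi+s(\xi'-\xi))\cdot(\xi'-\xi)$ has nonnegative jumps, and its
derivative is at least $-|\xi'-\xi|^2/(2t)$. Such pairs are dense in
$\overline\sigma\times\overline{\sigma'}$. Taking limits and convex
combinations, we get
$$
\big((\xi'+tp')-(\xi+tp)\big)\cdot(\xi'-\xi)\geq\tfrac12|\xi'-\xi|^2
$$
for all $\xi,\xi'$ and all $p\in\bar a(\xi)$, $p'\in\bar a(\xi')$. This gives
uniqueness and the Lipschitz bound.

For existence, let $a^s$ be the convolution of $a$ with a nonnegative mollifier
supported in $B(0,s)$. It is continuous and bounded by $\sup|a|$, so Brouwer's
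theorem gives a solution of $\xi_s=x-ta^s(\xi_s)$. Along a sequence $s\to0$,
the points $\xi_s$ converge to some $\xi$. Eventually $B(\xi_s,s)$ meets only
chambers whose closure contains $\xi$. So the distance from $a^s(\xi_s)$ to
$\bar a(\xi)$ tends to $0$, and we may take $R(x)=\xi$.

Let $\tau$ be a face, $\pi$ the orthogonal projection onto its direction, and
$\sigma$ a chamber with $\tau\subset\overline\sigma$. Any two such chambers are
connected through walls whose closures contain $\tau$. Hence
$\pi\bar a(\xi)=\{\pi a_\sigma(\xi)\}$ for $\xi\in\tau$. If $R(x)\in\tau$, it
follows that $R(x)$ solves
\begin{equation}\label{eq:tang}
\pi\big(x-\xi-ta_\sigma(\xi)\big)=0.
\end{equation}
Since $t|da_\sigma|\leq\frac12$, this equation has a unique solution $\xi$ in
the affine span of $\tau$, and the solution is affine in $x$. This bounds the
complexity.

Finally, almost every $x$ has a neighborhood on which $R$ is affine with values
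in a single face $\tau$. There, \eqref{eq:tang} gives
$Y\cdot dR=a_\sigma(R)\cdot dR$, which is~\eqref{eq:res}.
\end{proof}

To correct the sign of the jumps, we need a compactly supported function whose
creases are all convex.

\begin{lemma}\label{lemma:crease}
There are $\rho_0\in(0,1)$ and a piecewise quadratic function $\kappa$ on
$\RR^k$, supported in $B(0,1)$, such that all the jumps of $\nabla\kappa$ are
nonnegative, and the jump across $\{\xi_1=0\}$ is at least $1$ in
$B(0,\rho_0)$.
\end{lemma}
\begin{proof}
Let $\varphi:\RR^k\to\RR$ be convex, piecewise quadratic and of superlinear
growth. Its Legendre transform
$\varphi^*(x)=\sup_\xi(x\cdot\xi-\varphi(\xi))$ is finite, convex and piecewise
quadratic, and it is $C^1$ if and only if $\varphi$ is strictly
convex~\cite[Theorems 11.13 and 11.14]{RW}.

Put $q(\xi)=\frac12|\xi|^2$ and
$$
b=\big(q+|\cdot|_\infty\big)^*-\big(q+\max(|\cdot|_\infty,1)\big)^*.
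$$
This function is $C^1$ and piecewise quadratic, and $b(0)=1$. The terms added
to $q$ are $1$-Lipschitz, so both suprema at $x$ are attained in
$\overline B(x,1)$. Hence $b(x)=0$ for $|x|_\infty\geq2$. In particular $b$ is
not concave, and the largest eigenvalue $\mu$ of its Hessians on the chambers
is positive.

The $C^1$ function $\varphi=q-b/\mu$ has a nonnegative Hessian on each chamber,
and a degenerate one on some chamber. It is therefore convex but not strictly
convex, and $\varphi^*$ is not $C^1$. So the jumps of $\nabla\varphi^*$, which
are nonnegative by convexity, do not all vanish. For $|x|_\infty>2$ we have
$\nabla\varphi(x)=x$, whence $\varphi^*(x)=q(x)$. We obtain $\kappa$ from
$\varphi^*-q$ by a similarity of $\RR^k$ and multiplication by a positive
constant.
\end{proof}

\section{Proofs}

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:symp}]
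Put $V=\RR^{2n}/\Gamma$. The map $\ell=(\id,\Psi):O\to V\times V$ is isotropic
for $(-\omega)\oplus\omega$, which becomes standard after complex conjugation
of the first factor. Let $f=(f_1,f_2)$ be given by Theorem~\ref{theo:main} with
complements (i) and (ii). If the approximation is fine enough, each of the maps
$D_1=f_1$ and $D_2=\Psi^{-1}\circ f_2$ has the form $\id+u$, with
$|du|\leq\frac12$ and $|u|\leq\frac12\operatorname{dist}(\cdot,V\setminus O)$.
Extended by zero and lifted to $\RR^{2n}$, the map $u$ is
$\frac12$-Lipschitz. So $D_1$ and $D_2$ extend to homeomorphisms of $V$ fixing
$V\setminus O$, and are homeomorphisms of $O$. Then
$$
\Psi'=f_2\circ f_1^{-1}=\Psi\circ D_2\circ D_1^{-1}
$$
is a piecewise linear homeomorphism onto $O'$, as close to $\Psi$ as we wish in
the fine $C^1$-topology. It is symplectic because $f_1^*\omega=f_2^*\omega$,
and it agrees with $\Psi$ wherever $f=\ell$.
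\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hprin}]
By polar decomposition there is a unitary bundle injection
$T\Sigma\otimes\CC\to\Sigma\times\CC^n$. Its restriction to $T\Sigma$ is an
isotropic monomorphism. When such a monomorphism exists, the $C^0$-dense
$h$-principle of Gromov and Lees (see~\cite[Chapters 14 and 16]{EM}) states that
every continuous map to $\RR^{2n}$ is a uniform limit of smooth isotropic
immersions. For $k<n$, a generic isotropic immersion is an embedding. Now apply
Theorem~\ref{theo:main}.
\end{proof}

\subsection{Extension of isotropic graphs}
The constant in the next proposition depends on the number of pieces of the
graph, but not on their shapes.

\begin{prop}\label{prop:ext}
For $M\geq1$ and $0<\eta<1$ there is a constant $C=C(n,M,\eta)$ with the
following property. Let $0<\delta\leq1$, let
$A\subset\overline B(0,10)\subset\RR^k$ be compact, and let
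$F:\RR^k\to\RR^{2n-k}$ satisfy $\|F\|\leq\delta$. Assume that, on $A^\eta$, the
map $F$ has complexity at most $M$ and has a primitive $h$ with
$|h|\leq\delta$.

Then there is a map $F':\RR^k\to\RR^{2n-k}$ of complexity at most $C$, with a
primitive $h'$ on $\RR^k$, such that
$$
(F',h')=(F,h)\ \text{ on }A,\qquad\|F'\|\leq C\delta,\qquad|h'|\leq C\delta.
$$
\end{prop}
\begin{proof}
In this proof, \emph{bounded} and $\cO$ refer to constants depending only on
$n,M,\eta$. Write $F=(y,z)$ and $A_j=A^{j\eta/8}$. Let $0<\epsilon\leq\eta/16$
and $t=\epsilon/\delta$. The number $\epsilon$ is fixed in Step~4, and the
constants in Steps 1--3 do not depend on it.

\smallskip\noindent\emph{Step 1: shearing.}
The map $\Phi=\id-ty$ is a homeomorphism of $\RR^k$ with $2$-Lipschitz inverse,
and it moves points by at most $\epsilon$. Hence $\Phi(A)\subset A_1$ and
$\Phi^{-1}(A_7)\subset A^\eta$. Put
$$
F_1=(y_1,z_1)=F\circ\Phi^{-1},\qquad h_1=h\circ\Phi^{-1}.
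$$
The graph of $F_1$ is the image of the graph of $F$ by the linear map
$(x,y,z)\mapsto(x-ty,y,z)$, which preserves $\lambda$. So, on $A_7$, the map
$F_1$ has complexity at most $M$ and primitive $h_1$. We have
$|F_1|,|h_1|\leq\delta$ and $\Lip F_1\leq2\delta$, and $dh_1=\cO(\delta)$
by~\eqref{eq:prim}. Cover $A_6$ by a bounded number of balls contained in $A_7$.
Lemma~\ref{lemma:cx}, applied on each ball, shows that $h_1$ has bounded
complexity on $A_6$.

\smallskip\noindent\emph{Step 2: truncation.}
Let $s=\eta/(20\sqrt k)$. Cover $A_4$ by a bounded number of cubes
$\{|\xi-p|_\infty\leq s\}$ with $p\in A_4$, and put
$$
\chi(\xi)=\max_p\ \min\big(1,\max(0,2-|\xi-p|_\infty/s)\big).
$$
(If $A$ is empty, the proposition is trivial.) The function $\chi$ has bounded
complexity and Lipschitz constant. It equals $1$ on $A_4$ and $0$ outside $A_5$.
Replace each scalar component $v$ of $(y_1,z_1,h_1)$ by
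$$
\hat v=\max\big(-\delta\chi,\min(v,\delta\chi)\big)
$$
on $A_6$, and by $0$ elsewhere. The resulting maps $\hat y,\hat z,\hat h$ have
bounded complexity and norm $\cO(\delta)$. They agree with $y_1,z_1,h_1$ on
$A_4$ and vanish outside $A_5$. By Lemma~\ref{lemma:cx}, they are piecewise
affine for an arrangement $\scrH$ of bounded cardinality.

Define a piecewise quadratic function $u_0$ and a Whitney field $a_0$ by
$$
u_0=\tfrac12(\xi\cdot\hat y-\hat h),\qquad
a_0\cdot d\xi=du_0+\tfrac12\omega(\hat z,d\hat z).
$$
On $A_4$, Equation~\eqref{eq:prim} gives
$du_0=y_1\cdot d\xi-\frac12\omega(z_1,dz_1)$, that is, $a_0=y_1$. In particular
the jumps of $a_0$ vanish outside $W=\overline{A_5}\setminus A_4$. The second
derivatives of $\hat y,\hat z,\hat h$ vanish on each chamber, so
$|u_0|,|a_0|,|da_0|\leq C_1\delta$ there, with $C_1$ bounded. Hence the jumps
of $a_0$ are at least $-2C_1\delta$.

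\smallskip\noindent\emph{Step 3: correcting the jumps.}
For each $H\in\scrH$, cover $H\cap W$ by a bounded number of balls
$B(p,\rho_0\eta/8)$ with $p\in H\cap W$. For each ball, transport the function
$\kappa$ of Lemma~\ref{lemma:crease} by a similarity of ratio $\eta/8$ sending
$0$ to $p$ and $\{\xi_1=0\}$ to $H$. The resulting function $\kappa_{H,p}$
vanishes on $A_2$. The jumps of its gradient are nonnegative, and at least $1$
on $H\cap B(p,\rho_0\eta/8)$. Put
$$
u=u_0+2C_1\delta\sum_{H,p}\kappa_{H,p},\qquad
a\cdot d\xi=du+\tfrac12\omega(\hat z,d\hat z).
$$
Then $a$ is a Whitney field with nonnegative jumps, for an arrangement of
bounded cardinality. We have $u=u_0$ and $a=y_1$ on $A_2$, and both $u$ and $a$
vanish outside $B(0,12)$. On each chamber, $|u|,|a|,|da|\leq C_2\delta$ with
$C_2$ bounded.

\smallskip\noindent\emph{Step 4: filling and shearing back.}
Fix $\epsilon=\min(\eta/16,1/(2C_2))$. Then $t|da|\leq\frac12$, and
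Lemma~\ref{lemma:res} provides a map $R$. Define $F'=(y',z')$ and $h'$ by
$$
y'=t^{-1}(\id-R),\qquad z'=\hat z\circ R,\qquad h'=R\cdot y'-2u\circ R.
$$
The complexity of $F'$ is bounded. We have $|y'|\leq C_2\delta$ and
$\Lip y'\leq3/t=3\delta/\epsilon$, and $\|z'\|=\cO(\delta)$. Since $y'=0$
wherever $|R|>12$, we also have $h'=\cO(\delta)$. Using $x=R+ty'$ and
then~\eqref{eq:res}, we find
\begin{align*}
\gamma_{F'}^*\lambda&=R\cdot dy'-y'\cdot dR+\omega(z',dz')\\
&=d(R\cdot y')-2y'\cdot dR+\omega(z',dz')=dh'.
\end{align*}
Finally, let $x\in A$ and $\xi=\Phi(x)\in A_1$. Then
$t^{-1}(x-\xi)=y(x)=a(\xi)$, so $R(x)=\xi$ by uniqueness. Therefore
$F'(x)=F(x)$ and $h'(x)=\xi\cdot y_1(\xi)-2u_0(\xi)=h(x)$.
\end{proof}

\subsection{The global construction}
Given a scale $(r,\delta)$ for $\ell$, we fix balls $B_i(\rho)$ and colors as in
Lemma~\ref{lemma:cover}.

\begin{prop}\label{prop:global}
There are constants $C,\delta_0>0$, depending only on $n$, with the following
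property. If $\delta\leq\delta_0$ everywhere, there is a normal field $\nu$ such
that:
\begin{enumerate}
\item $|\nu|\leq C\delta r$ and $|d\nu|\leq C\delta$;
\item $\theta(\nu)=ds$ for a locally Lipschitz function $s$ on $\Sigma$;
\item $\ell+\nu$ maps each $B_i(1)$ into a union of at most $C$ affine
$k$-planes;
\item $\nu(m)=0$ if $\ell$ is totally geodesic on $B(m,4r(m))$.
\end{enumerate}
\end{prop}
\begin{proof}
Change the color of $i$ to $0$ whenever $\ell$ is totally geodesic on $B_i(2)$.
For $0\leq c\leq J$, put
$$
\rho_c=2-c/J,\qquad U_c=\bigcup_{\col(i)\leq c}B_i(\rho_c).
$$
We construct by induction on $c$ a normal field $\nu$ on $\Sigma$ and a locally
Lipschitz function $s$ on $U_c$ such that, for a constant $C_c$ depending only
on $n$:
\begin{itemize}
\item $|\nu|\leq C_c\delta r$ and $|d\nu|\leq C_c\delta$ on $\Sigma$;
\item $\theta(\nu)=ds$ and $|s|\leq C_c\delta r^2$ on $U_c$;
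\item $(\ell+\nu)(B_i(\rho_c))$ lies in at most $C_c$ affine $k$-planes if
$\col(i)\leq c$;
\item $\nu=0$ on $B_i(\rho_c)$ if $\col(i)=0$.
\end{itemize}
Each of the $J$ steps imposes an upper bound on $\delta_0$ that depends only on
$n$. The case $c=J$ is the proposition. For (4), note that $m\in B_i(1)$
implies $B_i(2)\subset B(m,4r(m))$.

For $c=0$ take $\nu=0$ and $s=0$. Assume that $\nu,s$ are given at stage $c-1$,
and put $U'=\bigcup_{\col(j)<c}B_j(\rho_c)$. Fix $i$ of color $c$, write
$\delta_i=\delta(m_i)$, and work in the chart at $m_i$. On
$D=\overline B(0,20)$, the functions $r$ and $\delta$ vary by a factor less than
$2$. So $\|\nu\|=\cO(\delta_i)$ and $s=\cO(\delta_i)$ in the chart.
Lemma~\ref{lemma:normal}(a) gives $\ell+\nu=\gamma_F\circ P_\nu$, with
$\|F\|=\cO(\delta_i)$. Put
$$
E=\overline{U'\cap B_i(4)},\qquad A=P_\nu(E),\qquad\eta=\frac1{4J}.
$$
Then $P_\nu^{-1}(A^\eta)\subset E^{2\eta}$. Since $\rho_{c-1}-\rho_c=4\eta$, the
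set $E^{2\eta}$ is covered by the balls $B_j(\rho_{c-1})$, where $j$ runs over
the neighbors of $i$ of color less than $c$. So, on $A^\eta$, the map $F$ has
complexity at most $JC_{c-1}$, and it has the primitive
$$
h=(s+\beta_\nu)\circ P_\nu^{-1}=\cO(\delta_i).
$$

Apply Proposition~\ref{prop:ext}, with a fixed multiple of $\delta_i$ in place
of $\delta$, to get $F'$ and $h'$. Let $\nu_i$ be the normal field on $D$
associated with $F'$ by Lemma~\ref{lemma:normal}(b), and put
$s_i=h'\circ P_{\nu_i}-\beta_{\nu_i}$. Then $\theta(\nu_i)=ds_i$, both
$\|\nu_i\|$ and $s_i$ are $\cO(\delta_i)$, and $(\ell+\nu_i)(D)$ lies in a
bounded number of $k$-planes. For $x\in E$, the point $\ell(x)+\nu(x)$ lies on
the graph of $F'$, because $F'=F$ on $A$. By uniqueness in
Lemma~\ref{lemma:normal}(b), and since $h'=h$ on $A$,
\begin{equation}\label{eq:agree}
\nu_i=\nu\quad\text{and}\quad s_i=s\quad\text{on }U'\cap B_i(4).
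\end{equation}

Return to the original scale. Let $\chi_i:\Sigma\to[0,1]$ be
$r_i^{-1}$-Lipschitz, equal to $1$ on $B_i(2)$ and to $0$ outside $B_i(3)$. The
balls $B_i(4)$ of color $c$ are disjoint, so the normal field
$$
\nu+\sum_{\col(i)=c}\chi_i(\nu_i-\nu)
$$
satisfies the required bounds. It equals $\nu_i$ on $B_i(2)$ and,
by~\eqref{eq:agree}, it equals $\nu$ on $U'$. The functions $s$ on $U'$ and
$s_i$ on $B_i(\rho_c)$ agree on overlaps, and define the required primitive on
$U_c$. This completes the induction.
\end{proof}

\subsection{Triangulation estimates}
\begin{prop}\label{prop:tri}
If $\delta_0$ is small enough, the map $f=\ell+\nu$ of
Proposition~\ref{prop:global} is a piecewise linear isotropic topological
immersion. If $\Sigma$ is closed, $\Gamma=0$ and $r$ is constant, then $f$ is
affine on the simplices of a smooth triangulation with at most $C_\ell r^{-k}$
simplices, where $C_\ell$ depends only on $\ell$.
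\end{prop}
\begin{proof}
In the chart at $m_i$ we have $f=\gamma_F\circ P_\nu$. So $f$ is a
$2$-bi-Lipschitz embedding on $B_i(1)$, and $F$ has finite complexity on
$P_\nu(B_i(1))$. The maps $P_\nu:B_i(1)\to\RR^k$ form a piecewise linear atlas,
because each transition map is locally the composition of some $\gamma_F$ with
an affine map. By (T1), there is a triangulation $\phi:|\scrK|\to\Sigma$ such
that each simplex is sent into some $B_i(1)$ and $f\circ\phi$ is affine on it.

Any such triangulation is smooth. Indeed, for a facet $\sigma$, the map
$P_\nu\circ\phi$ is affine and injective on $\sigma$. On its image, $F$ agrees
with an affine map $F_\sigma$ of slope $\cO(\delta_0)$. Apply the implicit
function theorem to~\eqref{eq:fix}, with $F_\sigma$ in place of $F$. It shows
that $P_\nu$ agrees on $\phi(\sigma)$ with a smooth map whose differential is
$\id+\cO(\delta_0)$. Hence $\phi|_\sigma$ is a smooth embedding. Since
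$\theta(\nu)$ is exact, \eqref{eq:theta} gives $f^*\omega=\ell^*\omega=0$ on
each facet.

It remains to construct such a triangulation with few simplices, when $\Sigma$
is closed and $r$ is constant. From now on, \emph{bounded} means bounded in
terms of $\ell$.

\smallskip\noindent\emph{A triangulation of $\RR^{2n}$.}
For each $i$, choose an arrangement $\scrH_i$ in $\RR^{2n}$, of bounded
cardinality, such that each of the $k$-planes covering $S_i=f(B_i(1))$ is an
intersection of members of $\scrH_i$. Take a cubical grid whose cubes have
diameter $r/100$. For each relatively open face $Q$ of the grid, of any
dimension, let $\scrH_Q$ be the union of the $\scrH_i$ such that
$Q\subset\overline B(\ell(m_i),2r)$. The cardinality of $\scrH_Q$ is bounded,
since the $m_i$ are $r/2$-separated and $\Sigma$ is covered by finitely many
sets on which $\ell$ is bi-Lipschitz.

Call \emph{cells} the nonempty intersections of each $Q$ with the faces of
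$\scrH_Q$. They are relatively open convex polytopes which partition
$\RR^{2n}$. If $Q'\subset\overline Q$, then $\scrH_{Q'}\supset\scrH_Q$, so the
boundary of a cell is a union of cells. Triangulate the cells by increasing
dimension, coning the boundary of each from an interior point. This gives a
triangulation $\scrK_0$ of $\RR^{2n}$ with a bounded number of simplices in
each cube.

\smallskip\noindent\emph{Lifting to $\Sigma$.}
In the chart at $m_i$, the set $S_i$ is a graph over an open set containing
$B(0,0.95)$. A cell which meets $S_i$ lies in a face of $\scrH_i$. So it is
contained in each of the $k$-planes covering $S_i$ that it meets, and has
dimension at most $k$.

Let $\cell$ be a $k$-dimensional cell meeting $S_i$ above $B(0,0.9)$. It is open
in one of these planes, say $\Pi$, and disjoint from the others. Near a point of
$\cell\cap S_i$, the graph $S_i$ is thus contained in $\Pi$, and so coincides
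with $\Pi$. Hence $\cell\cap S_i$ is open and closed in $\cell$, and
$\overline\cell\subset S_i$. The cells of smaller dimension meet $S_i$ in a
nowhere dense set. Therefore every point of $S_i$ above $B(0,0.9)$ belongs to a
closed $k$-cell contained in $S_i$.

Consequently, for $m\in B_i(\frac12)$, the smallest closed simplex of $\scrK_0$
containing $f(m)$ lies in $S_i$. It lifts by $f|_{B_i(1)}$ to a subset of
$\Sigma$ of diameter at most $r/50$. Two lifts which meet lie in a common ball
$B_j(1)$, where $f$ is injective. So the lift through $m$ does not depend on
$i$, faces of lifts are lifts, and two lifts which meet do so along a common
face. The lifts thus form a triangulation of $\Sigma$ of the type considered
above. Each index $i$ contributes a bounded number of simplices, and there are
$\cO(r^{-k})$ indices by a volume count.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{theo:main} and its complements]
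Choose a scale $(r,\sqrt r)$ with $\sqrt r\leq\delta_0$ and
$2C\sqrt r<\epsilon$. By Propositions~\ref{prop:global} and~\ref{prop:tri}, the
map $f=\ell+\nu$ is a piecewise linear isotropic topological immersion with the
required estimate. These propositions were proved in $\RR^{2n}/\Gamma$, which
gives (i). When $\Gamma=0$, the form $f^*\lambda-\ell^*\lambda$ is exact
by~\eqref{eq:theta}.

If $\ell$ is an embedding, then $(m,v)\mapsto\ell(m)+v$ is an embedding on a
neighborhood of the zero section of the normal bundle. For $r$ small enough,
$\nu$ takes values in this neighborhood, so $f$ is an embedding. For (ii), take
$r$ so small that $\ell$ is totally geodesic on $B(m,4r(m))$ for all $m\in Z$.

For (iii), let $\phi_1$ be a triangulation on whose simplices $f$ is affine,
and let $\phi_2$ be the prescribed one. With the notation of (T2), put
$$
G=(\phi_1\circ\phi_1'^{-1})\circ(\phi'_2\circ\phi_2^{-1}).
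$$
This is a locally bi-Lipschitz homeomorphism of $\Sigma$, as close to the
identity as we wish in the fine $C^1$-topology. The map $f\circ G\circ\phi_2$ is
piecewise linear, so $f\circ G$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rate}]
For (1), repeat the previous proof with the scale~\eqref{eq:scale}.
Proposition~\ref{prop:global} gives $\nu=\cO(N^{-2})$ and $d\nu=\cO(N^{-1})$,
and Proposition~\ref{prop:tri} bounds the number of simplices.

For (2), let $m_0$ be a maximum point of $|\ell|$. At $m_0$, the second
fundamental form in the normal direction $\ell(m_0)$ is definite. So the Gauss
map $m\mapsto d\ell(T_m\Sigma)$ is an immersion at $m_0$, and is bi-Lipschitz on
a ball $B$ around $m_0$. Put $\epsilon=\|f-\ell\|_{C^1}$. We may assume that
$\epsilon<\frac12$. On a facet $\sigma$, the image of $df$ is a fixed $k$-plane,
at distance $\cO(\epsilon)$ from $d\ell(T_m\Sigma)$ for each $m\in\sigma$. Hence
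$\sigma\cap B$ has diameter $\cO(\epsilon)$ and volume $\cO(\epsilon^k)$.
Summing over the facets gives $\operatorname{vol}(B)=\cO(\Lambda\epsilon^k)$.
\end{proof}

\subsection{Piecewise linear Darboux atlases}
We first translate Proposition~\ref{prop:ext} into a statement on symplectic
maps, using generating functions.

\begin{lemma}\label{lemma:straight}
For $M\geq1$ and $0<\eta<1$ there are $C,\delta_1>0$, depending only on
$n,M,\eta$, with the following property. Let
$g:\overline B(0,10)\subset\RR^{2n}\to\RR^{2n}$ be symplectic, with
$\|g-\id\|\leq\delta\leq\delta_1$. Let $A,E\subset B(0,3)$ be compact, and
assume that $g$ has complexity at most $M$ on $A^\eta$. Then there is a
symplectic map $g'$ on $\overline B(0,10)$, with $\|g'-\id\|\leq C\delta$, which
equals $g$ on $A$ and outside $E^\eta$, and has complexity at most $C$ near~$E$.
\end{lemma}
\begin{proof}
The linear isomorphism
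$$
(p,p')\mapsto(x,y)=\big(\tfrac12(p+p'),\,i(p'-p)\big)
$$
of $\CC^n\times\CC^n$ takes $\omega\oplus(-\omega)$ to
$\sum_{j=1}^{2n}dx_j\wedge dy_j$. Extend $g-\id$ to $\RR^{2n}$ with the same
norm, and put $P=\frac12(\id+g)$. The graph of $g$ corresponds to the graph of
$y=i(g-\id)\circ P^{-1}$, and $\|y\|\leq2\delta$. Since $g$ is symplectic, $dy$
is symmetric on $B(0,9)$. So $y=\nabla S$ there, with $S=\cO(\delta)$, and
$h=x\cdot y-2S$ is a primitive of $y$.

The map $y$ has complexity at most $M$ on $P(A)^{\eta/2}$. Apply
Proposition~\ref{prop:ext} in $\RR^{4n}$, with $k=2n$ and the compact set
$P(A)$, to get $y'$ and $h'$. The function $S'=\frac12(x\cdot y'-h')$ has
gradient $y'$, and $S'-S$ vanishes together with its gradient on $P(A)$. Take a
smooth function $\chi$, equal to $1$ on $P(E)^{\eta/8}$ and supported in
$P(E)^{\eta/2}$, with $C^2$-norm bounded in terms of $n$ and $\eta$. Put
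$$
y''=y+\nabla\big(\chi(S'-S)\big).
$$
Then $\|y''\|=\cO(\delta)$. For small $\delta$, the graph of $y''$ therefore
corresponds to the graph of a map $g'$ with $\|g'-\id\|=\cO(\delta)$.

We have $g'(p)=g(p)$ whenever $y''=y$ at $P(p)$, in particular on $A$ and
outside $E^\eta$. As $y''$ is a gradient on $B(0,9)$, the map $g'$ is
symplectic. For $p$ near $E$ and $\delta$ small, the point $\frac12(p+g'(p))$
lies in $P(E)^{\eta/8}$, where $y''=y'$. This bounds the complexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:atlas}]
Fix a metric on $X$ compatible with $\omega_X$, and a constant $\delta>0$, to be
chosen small in terms of $n$. By composing the charts of a locally finite
Darboux atlas with affine symplectic maps, we obtain a Darboux chart centered at
each point, isometric at that point, with locally uniform $C^2$-bounds. Apply
Lemma~\ref{lemma:cover} with a sufficiently small function $r$, and divide the
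chart at $m_i$ by $r_i$. This gives smooth charts $\varphi_i$ onto $B(0,100)$
such that $r_i\varphi_i$ is symplectic and preserves lengths up to a factor
$1.01$. Put $D_i(\rho)=\varphi_i^{-1}(B(0,\rho))$. The sets $D_i(\frac34)$ cover
$X$.

Call $i$ and $j$ \emph{adjacent} if $D_i(2)$ meets $D_j(2)$. An index is
adjacent to at most one index of each color. For adjacent $i,j$, let $T_{ij}$ be
the affine map tangent to $\varphi_i\circ\varphi_j^{-1}$ at $0$. It is
$2$-bi-Lipschitz, and $T_{ij}^{-1}\circ\varphi_i\circ\varphi_j^{-1}$ is
symplectic. If $r$ is small enough, then
$$
\|T_{ij}^{-1}\circ\varphi_i\circ\varphi_j^{-1}-\id\|\leq\delta
\quad\text{on }\overline B(0,11).
$$

List the pairs of colors $(c,c')$ with $c>c'$ in lexicographic order. Put
$\eta=1/(2J^2)$ and $\rho_p=2-2p\eta$. We construct by induction on $p$ maps
$\psi_i:D_i(100)\to\RR^{2n}$ such that, for a constant $C_p$ depending only
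on $n$:
\begin{itemize}
\item $\psi_i\circ\varphi_i^{-1}$ is symplectic and
$\|\psi_i\circ\varphi_i^{-1}-\id\|\leq C_p\delta$;
\item $\psi_i\circ\psi_j^{-1}$ has complexity at most $C_p$ on
$\psi_j(D_i(\rho_p)\cap D_j(\rho_p))$, whenever $(\col(i),\col(j))$ is among the
first $p$ pairs.
\end{itemize}
For $p=0$ take $\psi_i=\varphi_i$. Assume that stage $p$ is reached, write
$\rho=\rho_p$, and let $(c,c')$ be the next pair. We modify $\psi_i$ for each
$i$ of color $c$ which is adjacent to an index $j$ of color $c'$. The map
$g=T_{ij}^{-1}\circ\psi_i\circ\psi_j^{-1}$ is symplectic on $\overline B(0,10)$,
and $\|g-\id\|=\cO(\delta)$. Put
\begin{align*}
E&=\psi_j\big(\overline D_i(\rho-2\eta)\cap\overline D_j(\rho-2\eta)\big),\\
A&=\bigcup_{\col(l)<c'}\psi_j\big(\overline D_i(\rho-\eta)\cap
\overline D_j(\rho-\eta)\cap\overline D_l(\rho-\eta)\big).
\end{align*}
For $l$ adjacent to $j$, including $l=i$ and $l=j$, the map
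$\varphi_l\circ\psi_j^{-1}$ is $2$-Lipschitz on $B(0,10)$. So $A^{\eta/2}$ is
covered by at most $J$ sets $\psi_j(D_i(\rho)\cap D_j(\rho)\cap D_l(\rho))$ with
$\col(l)<c'$. The pairs $(c,\col(l))$ and $(c',\col(l))$ have already been
treated, and on such a set
$$
g=T_{ij}^{-1}\circ(\psi_i\circ\psi_l^{-1})\circ(\psi_j\circ\psi_l^{-1})^{-1}.
$$
Hence $g$ has complexity at most $JC_p^2$ on $A^{\eta/2}$.

Let $g'$ be given by Lemma~\ref{lemma:straight}, with $\eta/2$ in place of
$\eta$. Replace $\psi_i$ by $T_{ij}\circ g'\circ\psi_j$ on
$\psi_j^{-1}(B(0,10))$. The first property persists with a larger constant, and
the second now holds for $(c,c')$. The change takes place in
$\psi_j^{-1}(E^{\eta/2})\subset D_i(\rho-\eta)\cap D_j(\rho-\eta)$, and outside
$\psi_j^{-1}(A)$. So it avoids $D_l(\rho-\eta)$ whenever $\col(l)<c'$. The only
earlier pairs involving the color $c$ are the pairs $(c,c'')$ with $c''<c'$, so
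the second property persists for all earlier pairs.

There are fewer than $J^2$ steps. Hence one choice of $\delta$ suits all of
them, and the final radius is at least $1$. The maps
$r_i\psi_i:D_i(1)\to\RR^{2n}$ form the required atlas. The triangulation is
given by (T1), applied to these charts and the compact sets
$\overline D_i(\frac34)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} M.~Bertelson and J.~Distexhe, \emph{PL approximations of symplectic
manifolds}, arXiv:2112.10118.
\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the
$h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.
\bibitem{Et} S.~Etourneau, \emph{Approximation $C^1$ d'immersions isotropes
lisses par des immersions isotropes PL}, PhD thesis, Nantes.
\bibitem{Gra} B.~Gratza, \emph{Piecewise linear approximations in symplectic
geometry}, PhD thesis, ETH Z\"urich, 1998.
\bibitem{Hud} J.~F.~P. Hudson, \emph{Piecewise linear topology}, Benjamin, 1969.
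\bibitem{JR} F.~Jauberteau and Y.~Rollin, \emph{Isotropic maps and moment map
flow}, arXiv:2404.11347.
\bibitem{JRT} F.~Jauberteau, Y.~Rollin and S.~Tapie, \emph{Discrete geometry and
isotropic surfaces}, M\'em. Soc. Math. Fr. 161 (2019).
\bibitem{LL} J.-M. Lasry and P.-L. Lions, \emph{A remark on regularization in
Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.
\bibitem{Min} G.~J. Minty, \emph{Monotone (nonlinear) operators in Hilbert
space}, Duke Math. J. 29 (1962), 341--346.
\bibitem{Mun} J.~R. Munkres, \emph{Elementary differential topology}, revised
edition, Ann. of Math. Stud. 54, Princeton Univ. Press, 1966.
\bibitem{PS} M.~J.~D. Powell and M.~A. Sabin, \emph{Piecewise quadratic
approximations on triangles}, ACM Trans. Math. Software 3 (1977), 316--325.
\bibitem{RW} R.~T. Rockafellar and R.~J.-B. Wets, \emph{Variational analysis},
Grundlehren Math. Wiss. 317, Springer, 1998.
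\bibitem{Rol} Y.~Rollin, \emph{Polyhedral approximation by Lagrangian and
isotropic tori}, arXiv:2012.05777.
\bibitem{Rol2} Y.~Rollin, \emph{Symplectic maps and hyperK\"ahler moment map
geometry}, arXiv:2110.02679.
\bibitem{SW} T.~Sorokina and A.~J. Worsey, \emph{A multivariate Powell--Sabin
interpolant}, Adv. Comput. Math. 29 (2008), 71--89.
\bibitem{Whi} J.~H.~C. Whitehead, \emph{On $C^1$-complexes}, Ann. of Math. 41
(1940), 809--824.
\end{thebibliography}

\end{document}
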